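\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{mathptmx}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\lm}{\lambda}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\bias}{\mathrm{bias}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title{The threshold of algebraic algorithms for Max-XORSAT\\ and diluted spin glasses of large degree}
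\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The overlap gap property obstructs only stable algorithms, and in random XORSAT it is defeated by Gaussian elimination. We show that at large degree this gives no gain at leading order. Consider random Max-$K$-XORSAT, or any Boolean Max-CSP with random literals, with $N$ variables and $\lm N$ constraints. We allow the output bits to be polynomials of bounded degree over $\F_2$ in the signs, with coefficients that depend arbitrarily on the hypergraph. We also allow boundedly many adaptive rounds of local computation and slightly randomized Gaussian elimination. As $\lm\to\infty$, the best advantage over a random assignment is $(\ALG+o(1))\sqrt{\lm}N$, uniformly in the degree of the polynomials and the number of rounds. Here $\ALG$ is the value of the extended Parisi formula, and local algorithms already attain it. The proof makes no use of stability. It extracts a filtration from the linear relations among the quantities that the algorithm computes, and shows that the cavity fields are Gaussian martingales along it.
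\end{abstract}

\section{Introduction}\label{sec:intro}

This paper determines, to leading order at large degree, how well a class of algorithms that use linear algebra over finite fields can optimize the diluted $K$-spin model. Chen, Gamarnik, Panchenko and Rahman \cite{CGPR} proved that local algorithms miss the optimum of this model by a constant factor when $K\geq 4$ is even and the degree is large. Their proof, like its later refinements, relies on the stability of the algorithm. However, the model is a system of linear equations over $\F_2$, and the most obvious tool for such a system is unstable. We prove that the threshold of local algorithms survives when this tool is added. We start with the model and the algorithms.

\paragraph{The diluted model}
Let $G$ be the hypergraph on $[N]$ with $\lfloor\lm N\rfloor$ independent edges $e=(e_1,\ldots,e_K)$, each uniform on $[N]^K$. With independent fair bits $b_e$, the Hamiltonian of random Max-$K$-XORSAT is
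\begin{equation}\label{eq:xor}
H(\sg)=\sum_{e}(-1)^{b_e}\sg_{e_1}\cdots\sg_{e_K},\qquad \sg\in\{-1,1\}^N.
\end{equation}
Its maximum is $(P(K)+o_\lm(1))\sqrt{\lm}N$, where $P(K)$ is the ground state energy of the mean field $K$-spin model. Similarly, a general Boolean Max-CSP with random literals is described at large degree by a mixed spin glass, whose covariance function $\xi$ is read off from the Fourier coefficients of the predicate \cite{DMS,Sen,JMSS}. For \eqref{eq:xor} one has $\xi(q)=q^K$.

\paragraph{Local algorithms and the overlap gap}
The overlap gap method was introduced in \cite{GS} and sharpened in \cite{RV}. After \cite{CGPR}, it was extended to real polynomials of low degree and to shallow circuits \cite{GJW}. Incremental message passing \cite{Montanari,AMS} reaches an energy $\ALG(\xi)$, obtained by dropping the monotonicity constraint in the Parisi formula. Huang and Sellke \cite{HS} used a branching overlap gap property to show that Lipschitz algorithms cannot do better in even mean field models. Jones, Marwaha, Sandhu and Shi \cite{JMSS} transferred this bound to diluted models with even predicates. Matching local algorithms were given in \cite{AMS2,CHM}, under the assumption that the extended Parisi formula has a minimizer. All these upper bounds require that a small change of the instance causes a small change of the output.

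\paragraph{Algebraic algorithms}
For XORSAT this requirement excludes algorithms that really are better. The solutions of a satisfiable random system may split into distant clusters \cite{AM,IKKM}, yet Gaussian elimination finds one. In the unsatisfiable regime, Prange's algorithm \cite{Prange} solves a linearly independent subsystem exactly, and methods based on it can sample inside the shattered phase \cite{ZSSJ}. By itself it reaches energy $O(N)$. Followed by a greedy step, as in the Turbo Prange algorithm of \cite{Shutty}, it reaches energy of order $\sqrt\lm N$, the same order as message passing. Such hybrids are the classical benchmarks for several quantum optimization algorithms, and the usual restricted models of computation say nothing about them; see also the discussion in \cite{Bangachev}.

It is thus natural to ask whether some combination of elimination and message passing exceeds $\ALG$. Once $G$ is fixed, the output of Prange's algorithm is linear over $\F_2$ in the bits $b_e$. The output of a local algorithm is, up to a small error, a polynomial of bounded degree in these bits and in its random seed. Bounded degree is preserved under composition, so polynomials of bounded degree over $\F_2$ form a class that contains both. We also allow linear systems whose matrix depends on the results of earlier steps. We call the resulting algorithms \emph{algebraic}; the definition is in Section \ref{sec:def}.

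\paragraph{Main result}
The following statement is made precise in Theorem \ref{thm:main}.

\begin{theorem}[Informal]\label{thm:informal}
Consider random Max-$K$-XORSAT, or any Boolean Max-CSP with random literals. For every $\eps>0$ and all large enough $\lm$, the output of every algebraic algorithm satisfies
$$
\limsup_{N\to\infty}\ \frac{\e H(\sg)}{N}\leq(\ALG(\xi)+\eps)\sqrt\lm,
$$
and some local algorithm achieves $(\ALG(\xi)-\eps)\sqrt\lm$.
\end{theorem}

The degree of the polynomials and the number of rounds are chosen after $\lm$ and may be arbitrarily large compared to it. For even $K\geq4$ one has $\ALG(q^K)<P(K)$ (see \cite{HS} and \cite[Section 6]{Sellke}), so the suboptimality found in \cite{CGPR} persists for algebraic algorithms. The theorem needs neither an even predicate nor the existence of a minimizer. It concerns the leading order in $\lm$, as it must, since elimination does help at moderate $\lm$. It does not cover polynomials whose degree grows with $N$.

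\paragraph{A summary of the proof}
The branching overlap gap argument reveals the disorder gradually and follows the conditional mean of the output. For Gaussian elimination this conditional mean can stay at zero until almost all the signs are known, and then jump. We therefore give each vertex its own filtration, built from the algorithm.

Suppose first that $\sg_j$ is a function of a space $V_j$ of linear forms in the signs, of bounded dimension. A first moment argument shows that, apart from a few globally shared forms, the number of independent relations among neighbouring spaces is $O(\sum_j\dim V_j)$. The constant does not depend on $\lm$, and the bound is inherited by subspaces. We deduce that there are subspaces $V_j'\subset V_j$, of half the total dimension, such that a form in $V_j\setminus V_j'$ can be predicted by only $O(\log\lm)$ of the neighbours of $j$, in a suitable sense. Iterating gives a flag in each $V_j$.

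We then reveal these flags from the bottom up. A vertex has order $\lm$ neighbours, so almost all of the new information at each step is unpredictable to a given neighbour. Removing the predictable part gives a cavity spin. The cavity field built from these spins is a martingale with small steps, and the energy equals its correlation with the spin at the centre. The central limit theorem turns this into the stochastic control problem of \cite{AMS}, whose value is $\ALG$.

Polynomials of higher degree are treated one degree at a time, using the structure theory of Tao and Ziegler \cite{TZ}: given suitable polynomials of lower degree, they behave locally like linear forms. A round of elimination has the same conditional structure.

\subsection{The cavity property}

The structural statement that replaces the overlap gap property is the existence of these filtrations, which we call a \emph{layering}. Theorem \ref{thm:layer} states that the output of every algebraic algorithm has a layering. Theorem \ref{thm:energy} states that every random configuration with a layering has energy at most $(\ALG+o(1))\sqrt\lm N$. The second result involves no algebra. It applies to any algorithm for which a layering can be constructed.

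\paragraph{Outline of the paper}
Section \ref{sec:def} contains the definitions and Theorem \ref{thm:main}. In Section \ref{sec:proof} we define layerings and deduce the main result from Theorems \ref{thm:energy} and \ref{thm:layer}. These two theorems are proved in Sections \ref{sec:energy} and \ref{sec:layer}.

\section{Definitions and main result}\label{sec:def}

\paragraph{The model}
Fix $K\geq2$, $\kappa\geq1$ and functions $J_S\colon\F_2^\kappa\to\Reals$ indexed by the nonempty sets $S\subseteq[K]$. We assume that, under the uniform measure, they have mean zero and are pairwise orthogonal. Put
$$
\varphi(b;z)=\sum_SJ_S(b)\prod_{l\in S}z_l,\qquad \xi(q)=\sum_S\e J_S^2\,q^{|S|}.
$$
Each edge of $G$ carries an independent uniform $b_e\in\F_2^\kappa$, which we call its \emph{signs}. The Hamiltonian is
$$
H(\sg)=\sum_e\varphi_e(\sg),\qquad \varphi_e(\sg)=\varphi(b_e;\sg_{e_1},\ldots,\sg_{e_K}).
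$$
This includes \eqref{eq:xor}. For a predicate $f$ with random literals, take $\kappa=K$ and $J_S(b)=\hat f(S)\prod_{l\in S}(-1)^{b_l}$. Then $H$ is the number of satisfied constraints minus $\lfloor\lm N\rfloor\,\e f$. We write $\partial_i\varphi_e$ for the derivative of $\varphi_e$ in the variable at a vertex $i\in e$.

\paragraph{The threshold}
For a function $\gamma\geq0$ on $[0,1)$ with $\int\xi''\gamma<\infty$, let
\begin{equation}\label{eq:parisi}
\mathsf P(\gamma)=\sup_u\e\Bigl[\Bigl|W_{\xi'(1)}+\int_0^1\xi''\gamma\,u_t\,dt\Bigr|-\frac12\int_0^1\xi''\gamma\,(u_t^2+t)\,dt\Bigr],
\qquad \ALG(\xi)=\inf_\gamma\mathsf P(\gamma).
\end{equation}
The supremum is over filtered spaces carrying a Brownian motion $W$, and over processes with $|u_t|\leq1$ such that $u_t$ is known at Brownian time $\xi'(t)$. This is the stochastic control form of the zero temperature Parisi functional \cite{AC,AMS}. A nonzero $\xi'(0)$ acts as a random external field. The proof of Lemma \ref{lem:scheme} shows that step functions suffice in the infimum, so the regularity conditions imposed on $\gamma$ in \cite{AMS,HS} do not affect its value.

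\paragraph{Local algorithms}
A local algorithm is a factor of i.i.d.\ as in \cite{CGPR}. It computes $\sg_i$ by a fixed measurable rule from a ball of fixed radius around $i$, together with the signs and i.i.d.\ vertex labels in that ball.

\paragraph{Algebraic algorithms}
An algebraic algorithm has a complexity $s$ that does not depend on $N$. After seeing $G$, it chooses a graph $\Gamma$ on $[N]$ of maximum degree at most $s$, together with all the polynomials and functions below. These choices may depend on $G$ in any way, with no computational restriction. The algorithm then runs as follows.
\begin{enumerate}
\item \emph{Polynomial stage.} Each vertex receives the values of at most $s$ polynomials over $\F_2$ of degree at most $s$. Their variables are all the signs and any number of auxiliary fair bits.
\item \emph{At most $s$ elimination rounds.} Each round has a prime $p\leq s$ and a rate $\theta\in\{2^{-1},\ldots,2^{-s}\}$. Each vertex owns $s$ new unknowns in $\F_p$. It writes at most $s$ linear equations in the unknowns of its closed $\Gamma$-neighbourhood. The coefficients and right-hand sides are functions of the values held so far in that neighbourhood. Each equation is discarded independently with probability $\theta$. The unknowns then receive a uniformly random solution of the remaining system.
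\item \emph{Output.} The spin $\sg_i$ is a function of the values held in the closed $\Gamma$-neighbourhood of $i$.
\end{enumerate}
We require that, with probability $1-o(1)$, the left-hand sides written in each round are linearly independent. Otherwise the output is arbitrary.

The polynomial stage already contains all circuits of bounded depth made of parity gates of unbounded fan-in and arbitrary gates of bounded fan-in. In particular, it contains exact Gaussian elimination over $\F_2$ with any matrix determined by $G$, alternated with local steps any bounded number of times. The discards, whose rate may be arbitrarily small, are needed only for matrices that depend on the signs and for other fields. Every local algorithm is approximated by algebraic ones, by truncating the vertex degrees and discretizing the labels.

\paragraph{Main result}
Write $\sg^A$ for the output of an algorithm $A$.

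\begin{theorem}\label{thm:main}
For every $\varphi$ as above,
$$
\lim_{\lm\to\infty}\ \sup_{A\ \mathrm{algebraic}}\ \limsup_{N\to\infty}\frac{\e H(\sg^A)}{\sqrt\lm N}
=\lim_{\lm\to\infty}\ \sup_{A\ \mathrm{local}}\ \lim_{N\to\infty}\frac{\e H(\sg^A)}{\sqrt\lm N}
=\ALG(\xi).
$$
\end{theorem}

The model in \cite{CGPR} has no signs, but its main theorem also follows, with the constant $\ALG(q^K)$. Let $K$ be even and $n=2^\kappa$. Take density $n\lm$ and the single coefficient $J_{[K]}(b)=\sqrt n\,(n^{-1}-1_{\{b=0\}})$, so that $\xi(q)=(1-1/n)q^K$. The edges with $b_e=0$ form a hypergraph of density $\lm$, whose cut Hamiltonian is $n^{-1/2}H(\sg)-n^{-1}\sum_e\sg_{e_1}\cdots\sg_{e_K}$. By Hoeffding's inequality and a union bound, with high probability this is at most $n^{-1/2}H(\sg)+2\sqrt{\lm/n}\,N$ for all $\sg$. Now let $\lm\to\infty$ and then $n\to\infty$.

\section{Proof of the main result}\label{sec:proof}

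\subsection{A discrete control problem}

A \emph{$\delta$-scheme} consists of numbers $0\leq\tau_0\leq\cdots\leq\tau_m\leq1$, a filtration $\HH_0\subset\cdots\subset\HH_{m+1}$, random variables $X_0,\ldots,X_m$ and an $\HH_{m+1}$-measurable $\sg\in\{-1,1\}$, such that for $0\leq a\leq m$:
\begin{itemize}
\item $X_a$ is $\HH_{a+1}$-measurable, independent of $\HH_a$, and centred Gaussian with variance $\xi'(\tau_a)-\xi'(\tau_{a-1})$, where $\xi'(\tau_{-1})$ is read as $0$;
\item $\e\bigl(\e[\sg|\HH_a]\bigr)^2\geq\tau_a-\delta$.
\end{itemize}
Its \emph{value} is $\e\,\sg\sum_aX_a$. This is a discrete version of the control problem in \cite{AMS}.

\begin{lemma}\label{lem:scheme}
The supremum of the values of $0$-schemes is $\ALG(\xi)$. Every $\delta$-scheme has value at most $\ALG(\xi)+\sqrt{\delta\xi''(1)}$.
\end{lemma}

\begin{proof}
Let $v$ be the supremum. Given a $\delta$-scheme, put $\tau_a'=(\tau_a-\delta)_+$. By convexity of $t\mapsto\xi'(t_+)$, the variances for $\tau'$ are no larger than those for $\tau$. Using extra randomness, split $X_a$ into independent Gaussian parts $X_a'+X_a''$, where $X_a'$ has the variance prescribed by $\tau'$, and add $X'_0,\ldots,X_a'$ to $\HH_{a+1}$. This gives a $0$-scheme. Since $\sum_aX_a''$ has variance at most $\delta\xi''(1)$, the original value is at most $v+\sqrt{\delta\xi''(1)}$.

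It remains to show that $v=\ALG(\xi)$. Writing $|x|=\max_{\sg=\pm1}\sg x$ in \eqref{eq:parisi} and optimizing over $u$ gives
\begin{equation}\label{eq:lagr}
\mathsf P(\gamma)=\sup_\sg\Bigl(\e\,\sg W_{\xi'(1)}+\frac12\int_0^1\xi''\gamma\,(Q_\sg(t)-t)\,dt\Bigr).
\end{equation}
Here $Q_\sg(t)$ is the second moment of the conditional mean of $\sg$ at Brownian time $\xi'(t)$. Any $0$-scheme embeds in a Brownian filtration, by inserting independent bridges and continuing $W$ independently after time $\xi'(\tau_m)$. Then $Q_\sg(t)\geq t$ for all $t$, so $v\leq\mathsf P(\gamma)$.

For the converse we may assume $\xi''\not\equiv0$, since otherwise both sides equal $\e|W_{\xi'(1)}|$. Let $\tau_a=a/m$ and maximize $\e\,\sg W_{\xi'(1)}$ under the constraints
$$
\int_{\tau_{a-1}}^{\tau_a}\xi''\,(Q_\sg(t)-t)\,dt\geq0,\qquad 1\leq a<m.
$$
Mixing two choices by a coin known at time zero averages both the objective and $Q_\sg$. The choice $\sg\equiv1$ satisfies the constraints strictly. By Lagrange duality and \eqref{eq:lagr}, the constrained supremum equals $\mathsf P(\gamma)$ for a step function $\gamma\geq0$. As $Q_\sg$ is nondecreasing, the constraints give $Q_\sg(\tau_{a-1})\geq\tau_a-2/m$, so every feasible choice defines a $(2/m)$-scheme. Hence $\ALG(\xi)\leq v+\sqrt{2\xi''(1)/m}$ for all $m$.
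\end{proof}

\subsection{Layerings and their properties}

Call a hypergraph \emph{$\lm$-admissible} if it has at most $\lm N$ edges, each with $K$ distinct vertices, any two edges share at most one vertex, all degrees are at most $2K\lm$, and
\begin{equation}\label{eq:mix}
\sum_{i\in[N]}\Bigl|\frac1\lm\sum_{e:\,e_l=i}\ \prod_{l'\in S\setminus\{l\}}v_{e_{l'}}-\Bigl(\frac1N\sum_jv_j\Bigr)^{|S|-1}\Bigr|\leq\frac{3N}{\sqrt\lm}
\end{equation}
for all $l\in S\subseteq[K]$ and all $v\in[0,1]^N$.

Let $G^\circ$ be obtained from $G$ by deleting every edge that repeats a vertex, shares two vertices with another edge, or contains a vertex of degree above $2K\lm$. For large $\lm$, with high probability at most $N$ edges are deleted and $G^\circ$ is $\lm$-admissible. Indeed, the left side of \eqref{eq:mix} is convex in each $v_j$, so it suffices to take $v\in\{0,1\}^N$. Fix $v$ and a choice of sign for each absolute value. By Hoeffding's inequality, the resulting sum for $G$ exceeds $2N/\sqrt\lm+1$ with probability at most $e^{-2N}$. There are $4^N$ choices, and the deletions change the sum by at most $N/\lm$.

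An admissible hypergraph has two kinds of \emph{cells}.
\begin{itemize}
\item An edge $e$ is a cell. Its \emph{members} are its vertices, its signs are $b_e$, and it has no centre.
\item The \emph{star} of a vertex $i$ is a cell. Its members are the neighbours of $i$, its signs are $(b_e)_{e\ni i}$, and its \emph{centre} is $i$.
\end{itemize}
We write $j\in C$ if $j$ is a member of $C$, and $\bar C$ for the members together with the centre. The members of each cell are put in a uniformly random order, independently of everything else. Conditional expectations are always taken with the orders fixed. Expectations and norms also average over the orders.

Consider a finite probability space on which the signs are defined, with any joint law. A \emph{layering} consists of filtrations
$$
\FF^0=\FF_j^0\subset\FF_j^1\subset\cdots\subset\FF_j^T,\qquad j\in[N],
$$
with a common initial $\sigma$-field, and of \emph{screens} $\DD_{C,j}^t$ for $j\in C$ and $1\leq t\leq T$. A screen is a $\sigma$-field with $\FF_j^{t-1}\subset\DD_{C,j}^t\subset\FF_j^t$. The screens may depend on the orders, and the filtrations do not.

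Within a cell we reveal one layer at a time, first at the centre and then at the members in their order. Thus the \emph{past} $\PP_{C,j}^t$ is generated by the signs of $C$, by $\FF_k^{t-1}$ for all $k\in\bar C$, and by $\FF_k^t$ for $k$ the centre or a member preceding $j$. Put
$$
R=4(K+1)\bigl(1+\log(2K^2\lm)\bigr).
$$
With suprema over $\FF_j^t$-measurable $g$ such that $|g|\leq1$, define
\begin{align*}
\alpha_j^t&=\sum_{C\ni j}\sup_g\bigl\|\e[g|\DD_{C,j}^t\vee\PP_{C,j}^t]-\e[g|\DD_{C,j}^t]\bigr\|_2,\\
\beta_j^t&=\sup_g\Bigl(\sum_{C\ni j}\bigl\|\e[g|\DD_{C,j}^t]-\e[g|\FF_j^{t-1}]\bigr\|_2^2-R\,\bigl\|g-\e[g|\FF_j^{t-1}]\bigr\|_2^2\Bigr).
\end{align*}
The equality $\alpha_j^t=0$ says that the screen contains everything the cell can predict about layer $t$ at $j$. The equality $\beta_j^t=0$ says that, in $L^2$, new information at $j$ is predicted by at most $R$ cells.

Let $\alpha_j^0$ be the expected total variation distance between the uniform law and the law of $(b_e)_{e\ni j}$ given $\FF^0$. The \emph{defect} of the layering is
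$$
\frac1N\sum_j\eps_j,\qquad \eps_j=\alpha_j^0+\sum_{t=1}^T(\alpha_j^t+\beta_j^t).
$$
We use two elementary observations. First, conditioning on an atom of $\FF^0$ gives a layering with trivial initial $\sigma$-field, and the mean of its defect is at most the original defect. To see this, patch together the optimal functions $g$ on the atoms and apply Jensen's inequality. Second, changing a measure by $\delta$ in total variation changes conditional expectations of bounded functions by $O(\delta)$ in $L^1$, hence by $O(\sqrt\delta)$ in $L^2$. So, for fixed $\lm$ and $T$, the number $\eps_j$ is uniformly continuous in the joint law of the variables attached to the cells around $j$.

\begin{theorem}\label{thm:energy}
For every $\eps>0$ there is $\lm_0$ such that the following holds for $\lm\geq\lm_0$. Consider a layering of a $\lm$-admissible hypergraph, with trivial $\FF^0$ and defect at most $\lm^{-2}$. If $\sg_j\in\{-1,1\}$ is $\FF_j^T$-measurable for every $j$, then
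$$
\e\sum_e\varphi_e(\sg)\leq(\ALG(\xi)+\eps)\sqrt\lm N.
$$
\end{theorem}

It is essential that $\lm_0$ does not depend on the number of layers $T$. In the next theorem, the probability space is that of the signs and the run of the algorithm, given $G$, conditioned on the event that the system in every round is linearly independent.

\begin{theorem}\label{thm:layer}
Fix a large $\lm$, an algebraic algorithm and $\eps>0$. For all large $N$, with probability at least $1-\eps$ over $G$, there is a layering of $G^\circ$ with defect at most $\eps$ in which the output $\sg_j$ is $\FF_j^T$-measurable for all but $\eps N$ vertices.
\end{theorem}

\subsection{Completing the proof of Theorem \ref{thm:main}}

Local algorithms are approximated by algebraic ones. It is therefore enough to prove the upper bound for algebraic algorithms and the lower bound for local algorithms.

\paragraph{Upper bound}
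Fix $\eps$ and a large $\lm\geq\lm_0$, and apply Theorem \ref{thm:layer} with error $\delta$. Replace the spins at the exceptional vertices by $1$. Condition on an atom of $\FF^0$. Except with probability $\lm^2\delta$, the conditional defect is at most $\lm^{-2}$ and Theorem \ref{thm:energy} applies. The deleted edges contribute $O(N)$, and $|H|=O(\lm N)$ always. Letting $N\to\infty$ and then $\delta\to0$ gives
$$
\limsup_N\frac{\e H(\sg^A)}{N}\leq(\ALG(\xi)+\eps)\sqrt\lm+O(1),
$$
where the last term depends only on $\varphi$.

\paragraph{Lower bound}
We follow the message passing construction of \cite{AMS2,CHM}, starting from a $0$-scheme in place of a minimizer. Put $u_a=\e[\sg|\HH_a]$ and $q_a=\e u_a^2$ for $0\leq a\leq m+1$. Realize $X_a$ as the increment of a Brownian motion $W$ between times $\xi'(\tau_{a-1})$ and $\xi'(\tau_a)$. Sample each $u_a$ from its conditional law given $(u_{a'},X_{a'})_{a'<a}$, using independent randomness. This preserves the joint law of $(u,X)$.

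Let $Y_a=W_{\xi'(q_a)}$. Since $\tau_a\leq q_a$, the variables $X_0,\ldots,X_a$ are functions of $Y_0,\ldots,Y_a$ and of independent bridges. So there are measurable $f_a$ with values in $[-1,1]$, and a seed $\zeta$ independent of the Gaussian vector $Y$, such that
\begin{equation}\label{eq:SE}
u_a=f_a(\zeta,Y_0,\ldots,Y_{a-1}),\qquad \e Y_aY_{a'}=\xi'(\e u_au_{a'}).
\end{equation}
The value of the scheme is $\e u_{m+1}Y_{m+1}$.

Replace $f_{m+1},f_m,\ldots,f_0$, in this order, by $L^2$ approximations with values in $[-1,1]$ that are Lipschitz in $Y$ uniformly in $\zeta$. Choose each accuracy small in terms of the Lipschitz constants already fixed. Then the solution of the recursion \eqref{eq:SE}, and hence the value, changes arbitrarily little.

Give the vertices independent seeds $\zeta_i$ and define messages by
$$
u_{a,i\to e}=f_a\bigl(\zeta_i,(Y_{a',i\to e})_{a'<a}\bigr),\qquad
Y_{a,i\to e}=\frac1{\sqrt\lm}\sum_{e'\ni i,\ e'\neq e}\partial_i\varphi_{e'}\bigl((u_{a,j\to e'})_j\bigr).
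$$
Define $u_{a,i}$ and $Y_{a,i}$ in the same way without omitting an edge. Let $x_i=u_{m+1,i}$ and $x_{i\to e}=u_{m+1,i\to e}$, and round each $x_i$ independently to a spin with mean $x_i$. This is a local algorithm, so its limiting energy can be computed on the Poisson hypertree.

There each field is a sum of independent, centred, bounded terms divided by $\sqrt\lm$. By the central limit theorem and induction on $a$, the joint law of the messages converges to \eqref{eq:SE} as $\lm\to\infty$. Also $|x_i-x_{i\to e}|=O(\lm^{-1/2})$, and the vector $x_{\to e}=(x_{i\to e})_{i\in e}$ is independent of $b_e$. Since every $J_S$ has mean zero, Taylor's formula gives
$$
\e\varphi_e(x)=\sum_{i\in e}\e\bigl[x_i\,\partial_i\varphi_e(x_{\to e})\bigr]+O(1/\lm).
$$
The energy per vertex is therefore $\sqrt\lm\,\e\,x_iY_{m+1,i}+O(1)$. Lemma \ref{lem:scheme} finishes the proof. \qed

\section{The energy of a layered configuration}\label{sec:energy}

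In this section we prove Theorem \ref{thm:energy}. The letter $L$ denotes constants that depend only on $\varphi$. Terms $o(1)$ tend to zero as $\lm\to\infty$, uniformly in the hypergraph, the layering and the spins.

\subsection{Cavity processes}

Let $j\in C$, and let $g$ be $\FF_j^T$-measurable with $|g|\leq1$. The \emph{cavity process} of $g$ in $C$ is
$$
g_C^t=\e g+\sum_{r=1}^t\Delta g_C^r,\qquad \Delta g_C^r=\e[g|\FF_j^r]-\e[g|\DD_{C,j}^r].
$$
It keeps every second increment of the Doob martingale of $g$ along $\FF_j^0\subset\DD_{C,j}^1\subset\FF_j^1\subset\cdots$. By the inequalities of Burkholder and Doob \cite{HH}, for every $n\geq2$,
\begin{equation}\label{eq:burk}
\bigl\|\max_t|g_C^t|\bigr\|_n+\Bigl\|\Bigl(\sum_t(\Delta g_C^t)^2\Bigr)^{1/2}\Bigr\|_n\leq L_n.
\end{equation}
The omitted increments are orthogonal. The definitions of $\beta$ and $\alpha$ therefore give
\begin{equation}\label{eq:bessel}
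\sum_{C\ni j}\bigl\|\e[g|\FF_j^t]-g_C^t\bigr\|_2^2\leq R+\eps_j,\qquad
\sum_t\bigl\|\e[\Delta g_C^t|\PP_{C,j}^t]\bigr\|_2\leq\eps_j.
\end{equation}

Let $I$ be a set of members of $C$, with one such function $g_j$ for each $j\in I$. A \emph{transform} is a sum
$$
X=\sum_t\sum_{j\in I}h_j^t\,\Delta(g_j)_C^t,
$$
where $h_j^t$ is $\PP_{C,j}^t$-measurable and $\|\max_t|h_j^t|\|_4\leq L$. The pasts form a filtration, and each term is measurable with respect to the later pasts. Subtracting the drifts $w_j^t=h_j^t\,\e[\Delta(g_j)_C^t|\PP_{C,j}^t]$ therefore leaves a sum of martingale differences. By \eqref{eq:burk}, its second moment is at most $L|I|$. Write $\eps_I=\sum_{j\in I}\eps_j$. Using \eqref{eq:bessel} and $|\Delta g_C^t|\leq2$, we obtain
\begin{equation}\label{eq:transform}
\e\sum_{t,j}\bigl(|w_j^t|+|w_j^t|^2\bigr)\leq L\eps_I,\qquad |\e X|\leq L\eps_I,\qquad \e|X|\leq L\bigl(\sqrt{|I|}+\eps_I\bigr).
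\end{equation}

Transforms arise as follows. Take a multilinear polynomial in at most $K$ cavity processes in $C$, with bounded coefficients that depend on the signs of $C$. Update the processes one at a time in the order of the cell. The total change of the polynomial is a transform.

\subsection{The cavity identity}

For $j\in e$, let $c_{j,e}^t$ be the cavity process of $\sg_j$ in the cell $e$. For a neighbour $i$ of $j$, let $c_{j\to i}^t$ be its cavity process in the star of $i$. We omit the superscript when $t=T$. The \emph{cavity field} at $i$ is
$$
Z_i^t=\frac1{\sqrt\lm}\sum_{e\ni i}z_{e,i}^t,\qquad z_{e,i}^t=\partial_i\varphi_e\bigl((c_{j\to i}^t)_{j\in e\setminus\{i\}}\bigr).
$$

\begin{lemma}\label{lem:identity}
We have $\displaystyle\frac1{\sqrt\lm N}\,\e\sum_e\varphi_e(\sg)=\frac1N\sum_i\e\,\sg_iZ_i+o(1)$.
\end{lemma}

\begin{proof}
Fix an edge $e$ and put
$$
D_e=\sum_{j\in e}\|\sg_j-c_{j,e}\|_2^2+\sum_{i,j\in e,\ i\neq j}\|\sg_j-c_{j\to i}\|_2^2.
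$$
Two vertices lie in at most one common edge, so \eqref{eq:bessel} gives $\sum_eD_e\leq(R+1)N$. Each difference in $D_e$ is bounded in $L^{12}$ by \eqref{eq:burk}. By interpolation, its $L^3$ norm is at most $LD_e^{3/10}$.

Expand $\varphi_e(\sg)$ around $(c_{j,e})_j$. In the first order term for $i$, replace each $c_{j,e}$ inside $\partial_i\varphi_e$ by $c_{j\to i}$. Every error term contains two of the above differences, so H\"older's inequality gives
$$
\Bigl|\e\varphi_e(\sg)-\e\varphi_e\bigl((c_{j,e})_j\bigr)-\sum_{i\in e}\e(\sg_i-c_{i,e})z_{e,i}\Bigr|\leq LD_e^{3/5}.
$$

Next we show that $\e\varphi_e((c_{j,e})_j)$ and $\e\,c_{i,e}z_{e,i}$ are at most $L\sum_{j\in e}\eps_j$ in absolute value. At $t=0$ the cavity processes are deterministic, and this bound holds because the $J_S$ have mean zero under uniform signs. The subsequent change of the first expression is a transform in the cell $e$, so \eqref{eq:transform} applies.

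For the second expression, in each layer $t$ update first $c_{i,e}$ and then the $c_{j\to i}$, in the order of the star of $i$. The increment of $c_{i,e}$ is multiplied by $z_{e,i}^{t-1}$, which is $\PP_{e,i}^t$-measurable. The increment of $c_{j\to i}$ is multiplied by a variable measurable with respect to its past in the star, since that past contains $\FF_i^t$. The change is thus a sum of two transforms involving only vertices of $e$, and \eqref{eq:transform} applies again.

Finally, sum over $e$. By concavity, the total error is at most $L\lm^{2/5}(R+1)^{3/5}N+LN/\lm$. This is $o(1)\sqrt\lm N$, because $R=O(\log\lm)$.
\end{proof}

\subsection{The cavity field is Gaussian}

From now on $i$ is a uniformly random vertex, known at time zero, and $\e$ includes the average over $i$. Put
$$
m_j^t=\e[\sg_j|\FF_j^t],\qquad q_t=\frac1N\sum_j\e(m_j^t)^2.
$$
The sequence $q_t$ is nondecreasing and $q_T=1$. Update $Z_i$ one neighbour at a time, in the order of the star. Let $Q_i^t$ be the sum of the squares of its increments in layers $1,\ldots,t$.

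\begin{lemma}\label{lem:qv}
Uniformly in $t$, we have $\e\bigl|Q_i^t-\xi'(q_t)+\xi'(q_0)\bigr|=o(1)$.
\end{lemma}

\begin{proof}
A star has at most $L\lm$ members, and the sum of their $\eps_j$ has mean at most $L/\lm$. By \eqref{eq:transform}, any transform in the star, divided by $\lm$, is $o(1)$ in $L^1$.

Each step changes only one $z_{e,i}$. The identity $(z+\Delta)^2-z^2=2z\Delta+\Delta^2$ shows that $\lm Q_i^t$ differs from $\sum_{e\ni i}\bigl((z_{e,i}^t)^2-(z_{e,i}^0)^2\bigr)$ by a transform. So it suffices to prove that $\lm^{-1}\sum_{e\ni i}(z_{e,i}^t)^2=\xi'(q_t)+o(1)$ in $L^1$.

Replace each $c_{j\to i}^t$ by $m_j^t$. By \eqref{eq:burk} and \eqref{eq:bessel}, this costs $L\sqrt{R/\lm}$. If $i=e_l$, the term of the edge $e$ becomes
$$
\sum_{S,S'\ni l}J_S(b_e)J_{S'}(b_e)\prod_{l'\neq l}(m_{e_{l'}}^t)^{1_S(l')+1_{S'}(l')}.
$$
At the same cost, replace each factor $m_j^t$ or $(m_j^t)^2$ by the final value of its own cavity process in the star. Up to a bounded number of transforms, the sum over $e$ now equals its initial value, in which each of these factors is replaced by its expectation.

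Only the signs remain random. They are within $\alpha_i^0$ of being independent and uniform. By Chebyshev's inequality and the orthogonality of the $J_S$, we obtain
$$
\sum_S\e J_S^2\sum_{l\in S}\frac1\lm\sum_{e:\,e_l=i}\ \prod_{l'\in S\setminus\{l\}}\e(m_{e_{l'}}^t)^2+o(1).
$$
By \eqref{eq:mix}, this equals $\sum_S|S|\,\e J_S^2\,q_t^{|S|-1}=\xi'(q_t)$ up to $o(1)$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Suppose the claim fails along a sequence with $\lm\to\infty$, and fix $\delta>0$. Let $t_0=0$. As long as $t_{a-1}<T$, let $t_a$ be the largest $t$ with $q_t\leq q_{t_{a-1}+1}+\delta$. This ends with $t_m=T$ for some $m\leq1+1/\delta$. Define
$$
u_0=m_i^0,\quad X_0=Z_i^0,\qquad u_a=m_i^{t_{a-1}+1},\quad X_a=Z_i^{t_a}-Z_i^{t_{a-1}}\quad(1\leq a\leq m).
$$
Then
\begin{equation}\label{eq:control}
\e\,\sg_iu_a=\e u_a^2\geq q_{t_a}-\delta.
\end{equation}
The centre of a star is revealed first in each layer. Hence $u_a$ is known before any of the increments that form $X_a$.

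By \eqref{eq:transform}, the sum of the absolute values of the drifts of $Z_i$, and the sum of their squares, tend to zero in $L^1$. The martingale part is bounded in $L^2$, and so is $Z_i^0$. Pass to a subsequence along which $m$ is constant, $q_{t_a}\to\tau_a$, and $(\sg_i,u,X)$ converges in law. The expectation $\e\,\sg_iZ_i$ then converges to $\e\,\sg\sum_aX_a$. In the limit, let $\HH_a$ be generated by $u_0,\ldots,u_a,X_0,\ldots,X_{a-1}$, and let $\HH_{m+1}$ be generated by all the variables. We claim that this is a $\delta$-scheme.

Given $i$, and up to total variation $\alpha_i^0$, the variable $X_0$ is a sum of independent centred terms of size $O(\lm^{-1/2})$. By \eqref{eq:mix}, its conditional variance tends to $\xi'(\tau_0)$ in probability. So in the limit $X_0$ is Gaussian and independent of $u_0$.

Now let $a\geq1$. Every increment of $Z_i$ is at most $2\lm^{-1/2}$ times the largest absolute value taken by some $z_{e,i}$. By \eqref{eq:burk}, the fourth moment of the largest increment is at most $L/\lm$. After the drifts are removed, the largest increment still tends to zero in $L^2$. By Lemma \ref{lem:qv}, the sum of the squared increments forming $X_a$ tends to $\xi'(\tau_a)-\xi'(\tau_{a-1})$ in probability. The martingale central limit theorem \cite[Theorem 3.2]{HH} shows that $X_a$ is Gaussian with this variance in the limit.

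The same argument applies after the measure is weighted by any continuous function of $u_0,\ldots,u_a$, $X_0,\ldots,X_{a-1}$ with values in $[1,2]$, since this weight is known before the first increment. Hence $X_a$ is independent of $\HH_a$.

Finally, \eqref{eq:control} gives $\e(\e[\sg|\HH_a])^2\geq2\e\,\sg u_a-\e u_a^2\geq\tau_a-\delta$. This proves the claim. By Lemmas \ref{lem:scheme} and \ref{lem:identity}, the normalized energy converges to at most $\ALG(\xi)+\sqrt{\delta\xi''(1)}$. For small $\delta$ this is a contradiction.
\end{proof}

\section{Layerings of algebraic algorithms}\label{sec:layer}

In this section we prove Theorem \ref{thm:layer}. Now $\lm$ is fixed, and constants may depend on it. Cells and distances refer to $G^\circ$ unless stated otherwise. We write $N[i]$ for the closed neighbourhood of $i$, and $\F=\F_p$.

\subsection{Extending a layering by linear information}

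Consider a layering with top $\sigma$-fields $\BB_j=\FF_j^T$. Let $\BB_C$ be generated by the signs of $C$ and by $\BB_k$ for $k\in\bar C$. Let $y_j\in\F^s$ be random vectors, and let
$$
V_j\subset\F^s,\qquad \Rel_C\subset V_C:=\bigoplus_{k\in\bar C}V_k
$$
be random subspaces. We regard $y$ as the linear form $u\mapsto\sum_ku_k\cdot y_k$, and write $y|_U$ for its restriction to a subspace $U$. For subspaces $U_j\subset V_j$, put $U_C=\bigoplus_{k\in\bar C}U_k$.

\begin{lemma}\label{lem:extend}
For all $p,s,\eps$ there are $\eta>0$ and $\ell$ with the following property. Suppose that:
\begin{enumerate}
\item[\rm(E1)] $V_k$ and $\Rel_C$ are $\BB_j$-measurable whenever $k$ and $\bar C$ lie within distance $\ell$ of $j$.
\item[\rm(E2)] Given $\BB_j$, the form $y|_{V_j}$ is uniform. Given $\BB_C$, the form $y|_{V_C}$ is uniform among the forms with a prescribed, $\BB_C$-measurable, restriction to $\Rel_C$. These statements hold up to total variation errors whose expectations, summed over all $j$ and $C$, are at most $\eta N$.
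\item[\rm(E3)] $\displaystyle\e\max_{U_j\subset V_j}\Bigl(\sum_C\dim(\Rel_C\cap U_C)-2(K+1)\sum_j\dim U_j\Bigr)\leq\eta N$.
\end{enumerate}
Then at most $\ell$ layers can be added, increasing the defect by at most $\eps$, so that the new top $\sigma$-field at $j$ is generated by $\BB_j$ and $y|_{V_j}$.
\end{lemma}

\begin{proof}
\emph{One layer.} Take subspaces $U_j'\subset U_j\subset V_j$. For a set $I$ of members of $C$, let $E_C(I)$ be the direct sum of the spaces $U_k$, for $k\in I$ and for the centre, and of the spaces $U_k'$, for the other members. If $I_j$ is the set of members preceding $j$, put
$$
W_{C,j}=U_j\cap\bigl(E_C(I_j)+\Rel_C\bigr).
$$
This space contains $U_j'$. Call a vector $\chi\in U_j\setminus U_j'$ \emph{heavy} if
$$
\sum_{C\ni j}\p_{\rm order}(\chi\in W_{C,j})>R.
$$

Suppose that these spaces are $\BB_j$-measurable for the cells around $j$. Consider the layer that passes from $(\BB_j,y|_{U_j'})$ to $(\BB_j,y|_{U_j})$, with screens generated by $(\BB_j,y|_{W_{C,j}})$. Its past is generated by $\BB_C$ and $y|_{E_C(I_j)}$.

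Assume first that (E2) is exact. Then $y|_{W_{C,j}}$ is determined by the past, and given the past, $y|_{U_j}$ is a uniform extension of it. Hence $\alpha=0$ for this layer. To bound $\beta$, condition on $\BB_j$ and expand $g$ in the characters indexed by $\chi\in U_j$. By Parseval's identity, the sum over cells in the definition of $\beta$ is the expectation of
$$
\sum_{\chi\in U_j\setminus U_j'}|\hat g(\chi)|^2\sum_{C\ni j}\p_{\rm order}(\chi\in W_{C,j}),
$$
while the subtracted term is the expectation of $R\sum_{\chi\in U_j\setminus U_j'}|\hat g(\chi)|^2$. So $\beta$ is at most a constant times the probability that $j$ has a heavy vector. The errors in (E2) add $O(\sqrt\eta)$ to the defect of the layer.

\emph{Halving the dimension.} Given $U$, start with $U'=0$ and repeatedly add a heavy vector to some $U_j'$. To count the additions we use a version of the potential of Hart and Mas-Colell for the Shapley value \cite{HM}. If $C$ has $n$ members, let
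$$
\Psi_C=\sum_{a=0}^{n-1}\frac1{n-a}\binom na^{-1}\sum_{|I|=a}\dim\bigl(\Rel_C\cap E_C(I)\bigr).
$$
Since $n\leq2K^2\lm$, we have $0\leq\Psi_C\leq(1+\log(2K^2\lm))\dim(\Rel_C\cap U_C)$.

Adding $\chi$ to $U_j'$ increases $\dim(\Rel_C\cap E_C(I))$ by one if $j\notin I$ and $\chi\in E_C(I)+\Rel_C$, and leaves it unchanged otherwise. A uniform set of size $a$ avoids $j$ with probability $(n-a)/n$, and $|I_j|$ is uniform on $\{0,\ldots,n-1\}$. Therefore $\Psi_C$ increases by exactly $\p_{\rm order}(\chi\in W_{C,j})$. Each addition thus raises $\sum_C\Psi_C$ by more than $R$. By the choice of $R$, at all times
$$
\sum_j\dim U_j'\leq\frac1{4(K+1)}\sum_C\dim(\Rel_C\cap U_C).
$$
With (E3), this gives
\begin{equation}\label{eq:half}
\e\sum_j\dim U_j'\leq\frac12\,\e\sum_j\dim U_j+\eta N.
\end{equation}

\emph{Making the choice local.} Colour the vertices with boundedly many colours so that the vertices of each $\bar C$ have distinct colours. In a \emph{sweep}, go through the colours in order, and let each vertex of the current colour add its first heavy vector, if it has one. Simultaneous additions involve disjoint sets of cells, so \eqref{eq:half} remains valid.

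There are at most $sN$ additions in total. Among the first $n_0$ sweeps there is therefore one, with a deterministic index, in which the expected number of additions is at most $sN/n_0$. Stop after that sweep. A vertex that still has a heavy vector is within distance two of an addition made in that sweep. The expected number of such vertices is $O(N/n_0)$. Moreover, $U_j'$ is determined by the data within distance $O(n_0)$ of $j$.

\emph{Iteration.} Start from $U^{(0)}=V$ and apply this construction $m$ times, to obtain $U^{(0)}\supset\cdots\supset U^{(m)}$. Put $U^{(m+1)}=0$. Add $m+1$ layers, which reveal $y$ on $U^{(m)},\ldots,U^{(0)}$ in this order. In the first of them, only vertices with $U_j^{(m)}\neq0$ can have a heavy vector. By \eqref{eq:half}, their expected number is at most $(2^{-m}s+2\eta)N$. The defect increases by
$$
O\bigl(2^{-m}+m/n_0+(m+1)\sqrt\eta\bigr).
$$
Choose $m$, then $n_0$, then $\eta$ to make this at most $\eps$. Finally, choose $\ell>m$ so large that (E1) gives all the required measurability.
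\end{proof}

\subsection{Relations on a random hypergraph are sparse}

We verify (E3) for multilinear forms, which covers both stages of the algorithm. For a $k$-linear form $\Lambda$ on a finite dimensional vector space over $\F$, let
$$
\bias(\Lambda)=\e_h\exp\bigl(2\pi\mathrm i\,\Lambda(h_1,\ldots,h_k)/p\bigr),\qquad |\Lambda|=-\log_p\bias(\Lambda).
$$
The number $|\Lambda|$ is the \emph{analytic rank}. For $k=1$ it is infinite unless $\Lambda=0$. We use three known facts.
\begin{enumerate}
\item[(R1)] Analytic rank is subadditive and invariant under nonzero scalars \cite{Lovett}.
\item[(R2)] If $|\Lambda|\leq r$, then $\Lambda$ is a sum of at most $c(p,k,r)$ products of two multilinear forms in complementary nonempty sets of the arguments \cite{Janzer,Milicevic}.
\item[(R3)] If $|f_l|\leq1$ and $f_l$ does not depend on $h_l$, then $\bigl|\e_h\,e^{2\pi\mathrm i\Lambda(h)/p}\prod_lf_l(h)\bigr|\leq\bias(\Lambda)^{1/2^k}$. This follows from $k$ applications of the Cauchy--Schwarz inequality.
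\end{enumerate}
We write $\dist$ for distance in analytic rank.

Suppose that each vertex $j$ has a linear map $\Lambda_j$ from $\F^s$ to $k$-linear forms. Let $\Pi$ be a space of such forms with $\dim\Pi\leq r$. For $I\subset[N]$ and $u\in(\F^s)^I$, put $\Lambda(u)=\sum_{j\in I}\Lambda_j(u_j)$, and let
$$
\Rel(I)=\bigl\{u\in(\F^s)^I:\dist(\Lambda(u),\Pi)\leq r\bigr\},\qquad \Lambda[i]=\Lambda\bigl((\F^s)^{N[i]}\bigr).
$$
For an integer $F\geq2r+2$, call $i$ \emph{$F$-regular} if, for all but a fraction $1/F$ of the tuples $(i_2,\ldots,i_K)\in[N]^{K-1}$,
\begin{equation}\label{eq:regular}
\dist\bigl(\Lambda(u),\,\Pi+\Lambda[i_2]+\cdots+\Lambda[i_K]\bigr)>F\quad\text{for all }u\in(\F^s)^{N[i]}\setminus\Rel(N[i]).
\end{equation}
In that case no $u\in(\F^s)^{N[i]}$ has $r<\dist(\Lambda(u),\Pi)\leq F$. By (R1), $\Rel(I)$ is then a subspace for every $I\subset N[i]$.

Call $j$ \emph{good} if all vertices of $N[j]$ are $F$-regular. For good $j$, let $V_j$ be a complement of $\Rel(\{j\})$ in $\F^s$, chosen by a fixed rule. For the other $j$, let $V_j=0$. Every cell with $V_C\neq0$ lies in $N[i]$ for some regular $i$.

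\begin{lemma}\label{lem:sparse}
For all $p,k,s,r,\eps$ there is $F_0$ such that, with high probability, $G$ has the following property. For all $(\Lambda_j)$ and $\Pi$ as above, all $F\geq F_0$ and all subspaces $U_j\subset V_j$,
$$
\sum_C\dim\bigl(\Rel(\bar C)\cap U_C\bigr)\leq(K+1)\sum_j\dim U_j+\eps N.
$$
\end{lemma}

\begin{proof}
We first prove a linear analogue of the edge--vertex entropy inequality \cite{BS}. Let $A_i\subset(\F^s)^{N[i]}$ be subspaces with $A_i\cap\Rel(N[i])=0$, and with $A_i=0$ if $i$ is not regular. For each edge of $G^\circ$, let $M_e\subset\bigoplus_{i\in e}A_i$ be a subspace all of whose elements $(a_i)$ satisfy $\dist(\sum_i\Lambda(a_i),\Pi)\leq Kr$. We claim that for every $\delta>0$, if $F_0$ is large, then with high probability all such families satisfy
\begin{equation}\label{eq:edge}
\sum_e\dim M_e\leq\sum_i\dim A_i+\delta N.
\end{equation}

Let $s'$ bound the dimensions of the $A_i$, and let $n$ be a large constant. Choose independent uniform vectors $h_l^a$ for $l\in[k]$ and $a\in[n]$. For a form $\Lambda$, define the array
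$$
\omega(\Lambda)=\bigl(\Lambda(h_1^{a_1},\ldots,h_k^{a_k})\bigr)_{a\in[n]^k}\in\F^{n^k}.
$$
By (R2), $\omega$ maps all forms of analytic rank at most $Kr$ into a fixed set $\mathcal L_0$ of size $p^{O(n^{k-1})}$. Put $\mathcal L=\omega(\Pi)+\mathcal L_0$. For $\iota\in[N]^K$, let $\rho(\iota)$ be the largest dimension of a subspace of $\bigoplus_lA_{\iota_l}$ that is mapped into $\mathcal L$ by $(a_l)\mapsto\sum_l\omega(\Lambda(a_l))$. Then $\dim M_e\leq\rho(e)$ for every $\omega$.

By \eqref{eq:regular}, for all but a fraction $K/F$ of the tuples $\iota$, every nonzero $(a_l)$ satisfies $\dist(\sum_l\Lambda(a_l),\Pi)>F$. Fix such a tuple, $d$ linearly independent elements of $\bigoplus_lA_{\iota_l}$, and $d$ elements of $\Pi$. The corresponding differences are $d$ forms whose nontrivial linear combinations all have analytic rank above $F$.

Consider a nontrivial character of their $d$ arrays. Choose an index $a\in[n]^k$ at which it has a nonzero coefficient, and fix all the vectors except $h_1^{a_1},\ldots,h_k^{a_k}$. Every other index omits one of these $k$ vectors. By (R3), the mean of the character is at most $p^{-F/2^k}$ in absolute value. If $F_0$ is large in terms of $n$, the $d$ arrays therefore all lie in $\mathcal L_0$ with probability at most $2(|\mathcal L_0|p^{-n^k})^d$. The number of choices made above is bounded independently of $n$, so
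$$
\e_\omega\,N^{-K}\sum_\iota p^{n^k\rho(\iota)}\leq p^{O(n^{k-1})}+\frac KF\,p^{Ks'n^k}.
$$
Choose $n$, and then $F_0$, so that the right side is at most $p^{\delta n^k/(2\lm)}$. Fix an $\omega$ for which the average over $\iota$ obeys this bound.

The function $\rho$ is determined by the set $\mathcal L$, the dimensions $d_i=\dim A_i$, and the arrays of a basis of each $A_i$. Fix such data, with the above bound on the average. The edges of $G$ are independent and uniform, so Markov's inequality gives
$$
\p\Bigl(\sum_{e\in G}\rho(e)>\sum_id_i+\delta N\Bigr)\leq p^{-n^k(\sum_id_i+\delta N/2)}.
$$
There are $O(1)$ sets $\mathcal L$, at most $(s'+1)^N$ sequences $(d_i)$, and $p^{n^k\sum_id_i}$ choices of the arrays. For large $n$, the union bound proves \eqref{eq:edge}.

We now apply \eqref{eq:edge} twice. Write $u_j=\dim U_j$, and let $\nu_e$ and $\nu_i$ denote $\dim(\Rel(\bar C)\cap U_C)$ for the edge $e$ and for the star of $i$. Taking $A_j=U_j$ gives
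\begin{equation}\label{eq:nue}
\sum_e\nu_e\leq\sum_ju_j+\delta N.
\end{equation}
Next, let $A_i$ be a complement of the relations in $\bigoplus_{j\in N[i]}U_j$, and let $A_e$ be a complement of the relations in $\bigoplus_{j\in e}U_j$. For $i\in e$, projection along $\Rel(N[i])$ is an injection $\pi_i\colon A_e\to A_i$. The space
$$
M_e=\Bigl\{(\pi_ia_i)_{i\in e}:a_i\in A_e,\ \sum_ia_i=0\Bigr\}
$$
has dimension $(K-1)\dim A_e$, and by (R1) it satisfies the hypothesis of \eqref{eq:edge}. Hence
$$
(K-1)\sum_e\Bigl(\sum_{j\in e}u_j-\nu_e\Bigr)\leq\sum_i\Bigl(\sum_{j\in N[i]}u_j-\nu_i\Bigr)+\delta N.
$$
Two edges share at most one vertex, so $\sum_i\sum_{j\in N[i]}u_j=\sum_ju_j+(K-1)\sum_e\sum_{j\in e}u_j$. With \eqref{eq:nue}, this gives $\sum_i\nu_i\leq K\sum_ju_j+K\delta N$. Add \eqref{eq:nue} and take $\delta=\eps/(K+1)$.
\end{proof}

\subsection{The polynomial stage}

Here $p=2$, and the probability space is the vector space of all signs and auxiliary bits. The induction on the degree requires non-classical polynomials. In this subsection, a \emph{polynomial of degree at most $k$} is a map $P$ to $\Reals/\Z$ with $P(0)=0$ whose differences of order $k+1$ all vanish. Ordinary polynomials are included by subtracting the constant term and identifying $\F_2$ with $\frac12\Z/\Z$. The following facts are from \cite{TZ}.
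\begin{enumerate}
\item[(P1)] The polynomial $2P$ has degree at most $k-1$, and $P$ takes values in $2^{-k}\Z/\Z$.
\item[(P2)] The $k$-th difference $d^kP$ is a $k$-linear form over $\F_2$, and $\|e^{2\pi\mathrm iP}\|_{U^k}^{2^k}=\bias(d^kP)$.
\item[(P3)] If $|d^kP|\leq r$, then $P$ is a function of at most $c(k,r)$ polynomials of degree at most $k-1$.
\end{enumerate}
Let $y(P)\in\F_2$ be the first binary digit of $P$. Then $P$ is determined by $y(P)$ and $2P$. For $u\in\{0,1\}^n$, the sum $\sum_au_aP_a$ equals $\frac12\sum_au_ay(P_a)$ plus a function of the $2P_a$. This has two consequences for the bit $\sum_au_ay(P_a)$.
\begin{enumerate}
\item[(Low)] If $|\sum_au_ad^kP_a|\leq r$, the bit is a function of the $2P_a$ and of $c(k,r)$ other polynomials of degree below $k$.
\item[(High)] If $|\sum_au_ad^kP_a|>F$, the corresponding sign has correlation at most $2^{k(n+n')}2^{-F/2^k}$ with every function, bounded by one, of $n'$ polynomials of degree below $k$.
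\end{enumerate}
For (High), expand in characters of the $n+n'$ polynomials of lower degree and use that the $U^k$ norm bounds the correlation with each character.

\begin{proposition}\label{prop:poly}
For all $k,s,\eps$ there is $s^*$ such that, with high probability, $G$ has the following property. Whenever each vertex is given $s$ polynomials of degree at most $k$, there is a layering with defect at most $\eps$ and $T\leq s^*$ such that:
\begin{itemize}
\item each $\FF_j^T$ is contained in the $\sigma$-field generated by $s^*$ polynomials of degree at most $k$;
\item for all but $\eps N$ vertices $j$, the polynomials of $j$ are $\FF_j^T$-measurable.
\end{itemize}
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=0$, take the trivial layering with $T=0$. Let $k\geq1$, and let $P_{j,1},\ldots,P_{j,s}$ be the polynomials of $j$. Put
$$
\Lambda_j(u)=\sum_au_a\,d^kP_{j,a},\qquad y_j=\bigl(y(P_{j,a})\bigr)_{a\leq s}.
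$$
Take $\eta$ from Lemma \ref{lem:extend} with error $\eps/2$, and let $\delta$ be small compared to $\eta$ and $\eps$. Let $F(\cdot)$ be a rapidly growing function, specified below.

\emph{Regularization.} We claim that there are a bounded $r$ and a space $\Pi$, with a basis $d^kQ_1,\ldots,d^kQ_d$ and $d\leq r$, such that:
\begin{enumerate}
\item[(a)] every nonzero element of $\Pi$ has analytic rank above $F(r)$;
\item[(b)] all but $\delta N$ vertices are $F(r)$-regular.
\end{enumerate}
The argument combines polynomial regularization \cite{GT} with pinning, as used for linear systems in \cite{ACGM}. Start with $\Pi=0$ and $r=1$, and follow the bounded quantity $\Phi=N^{-1}\sum_i|\Rel(N[i])|$.

If (a) fails, replace $\Pi$ by a complement of an offending element, and replace $r$ by $r+F(r)$. By (R1), $\Phi$ does not decrease.

If (a) holds and (b) fails, choose $F(r)$ random tuples $(i_2,\ldots,i_K)$ and add their spaces $\Lambda[i_l]$ to $\Pi$. Replace $r$ by the larger of $F(r)$ and the new dimension. Each irregular $i$ gains an element of $\Rel(N[i])$ with probability at least $1/2$. So, for some choice of the tuples, $\Phi$ increases by at least $\delta/2$.

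The second step can occur only boundedly many times, and the first step lowers the dimension. This proves the claim.

\emph{The lower layers.} Give each regular vertex $i$ the following polynomials of degree below $k$: all the $2Q_a$, all the $2P_{j,a}$ with $j\in N[i]$, and the polynomials supplied by (Low) for each element of $\Rel(N[i])$. Together with the bits $y(Q_a)$, they determine $y$ on $\Rel(N[i])$. Their number is bounded in terms of $r$, independently of $F$.

Apply the induction hypothesis to them with error $\delta$. It gives a layering whose complexity is at most some $s_1(r)$, again independent of $F$. We may therefore choose $F(r)$ in advance to be as large as we wish in terms of $r$, $s_1(r)$ and $\delta$. We also take it above the value $F_0$ of Lemma \ref{lem:sparse} with error $\delta$. Since $r$ is bounded, only finitely many events of high probability are involved.

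Adjoin the bits $y(Q_1),\ldots,y(Q_d)$ to all the $\sigma$-fields of this layering, including $\FF^0$ and the screens. Define $V_j$ as before Lemma \ref{lem:sparse}. All the spaces are deterministic given $G$, so (E1) holds. We check the other hypotheses of Lemma \ref{lem:extend} in two cases.

\emph{The case $k\geq2$.} The signs have degree below $k$. By (a) and (High), the adjoined bits are as close as we wish to being uniform and independent of the signs and lower layers around any given vertex. Adjoining exactly independent bits does not change the defect, so the defect is now at most $2\delta$.

Let $\Rel_C=\Rel(\bar C)\cap V_C$. Then (E3) follows from Lemma \ref{lem:sparse}. If $u\in V_C\setminus\Rel_C$, then $\dist(\Lambda(u),\Pi)>F(r)$. By (High), $u\cdot y$ is as close as we wish to being uniform given $\BB_C$. The same holds for $u\in V_j\setminus\{0\}$ given $\BB_j$. On the other hand, $y|_{\Rel_C}$ is $\BB_C$-measurable, except for the $O(\delta N)$ cells that meet an exceptional vertex of the lower layering. Fourier inversion gives (E2).

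\emph{The case $k=1$.} Now all the polynomials are linear forms, and the lower layering consists only of $\FF^0$, which is generated by $\Pi$. Let $B_C$ be the span of the sign bits of $C$. Every space $Y$ of linear forms satisfies
\begin{equation}\label{eq:lead}
\sum_C\dim(B_C\cap Y)\leq(K+1)\dim Y.
\end{equation}
Indeed, order the variables. The dimension of a space is the number of variables that occur as the leading variable of one of its elements, and each sign bit belongs to $K+1$ cells.

Taking $Y=\Pi$ in \eqref{eq:lead} shows that the signs of all but boundedly many stars are uniform given $\FF^0$. So the defect is $O(1/N)$. Put
$$
\Rel_C=\{u\in V_C:\Lambda(u)\in\Pi+B_C\}.
$$
Then (E2) is exact. Given $U_j\subset V_j$, let $Y=\Pi+\sum_j\Lambda_j(U_j)$. We have
$$
\dim(\Rel_C\cap U_C)\leq\dim\bigl(\Rel(\bar C)\cap U_C\bigr)+\dim(B_C\cap Y).
$$
So (E3) follows from Lemma \ref{lem:sparse} and \eqref{eq:lead}.

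\emph{Conclusion.} In both cases Lemma \ref{lem:extend} applies. Let $j$ be good and not exceptional in the lower layering. The new top $\sigma$-field at $j$ determines $y$ on $V_j$, $y$ on $\Rel(\{j\})$, and all the $2P_{j,a}$. It therefore determines all the $P_{j,a}$. Only $O(\delta N)$ vertices are excluded. The bounds on $T$ and on the number of generating polynomials are clear from the construction.
\end{proof}

\subsection{The elimination rounds}

\begin{proof}[Proof of Theorem \ref{thm:layer}]
Enlarge $\Gamma$ so that it joins all neighbours in $G^\circ$. Its degree remains bounded. The discards are determined by finitely many fair bits at each vertex. For the analysis we count these bits among the values held after the polynomial stage, although the algorithm does not look at them.

Conditioning on linear independence changes the law of the run by $o(1)$ in total variation. The number of layers will be bounded independently of $N$, so this conditioning changes all the error terms below by $o(1)$ per vertex.

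We prove the following statement by induction on $n$. For all $\rho$ and $\eps$ and all large $N$, with probability at least $1-\eps$ over $G$, there are a layering with boundedly many layers and defect at most $\eps$, and a set $\mathcal E$ of at most $\eps N$ vertices, such that:
\begin{itemize}
\item all its $\sigma$-fields are determined by the signs, the auxiliary bits and the first $n$ rounds;
\item for $j\notin\mathcal E$, the values held after round $n$ within $\Gamma$-distance $\rho$ of $j$ are $\FF_j^T$-measurable.
\end{itemize}
The case $n=0$ is Proposition \ref{prop:poly}. The statement for the last round, with $\rho=1$, is the theorem.

Consider round $n+1$. Let $y_j$ be the vector of its unknowns within $\Gamma$-distance $\rho$ of $j$, padded with zeros to a fixed length $s'$. Let $\Lambda_j(u)$ be the restriction of the form $u\cdot y_j$ to the solution space of the homogeneous retained system. We use the definitions preceding Lemma \ref{lem:sparse}, with $k=1$, $r=0$ and $\Pi=0$. Thus $\Rel(I)$ consists of the forms in $(y_j)_{j\in I}$ that are linear combinations of retained left-hand sides.

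\emph{Relations have short derivations.} The written equations are linearly independent, so a form has at most one representation as a combination of their left-hand sides. If this representation uses more than $D$ equations, they are all retained with probability at most $(1-\theta)^D$. For a fixed set $I$, it follows that
\begin{equation}\label{eq:short}
\p\bigl(\text{some element of }\Rel(I)\text{ uses more than }D\text{ equations}\bigr)\leq p^{s'|I|}(1-\theta)^D+o(1).
\end{equation}
Split a representation into connected components, joining two equations if they share an unknown. Different components involve disjoint sets of unknowns, and each has a nonzero sum. So each component involves an unknown that appears in the form. A representation with at most $D$ equations therefore lies within $\Gamma$-distance $D'=O(D+\rho)$ of $I$.

\emph{Most vertices are regular.} Apply \eqref{eq:short} to $I=N[i]\cup N[i_2]\cup\cdots\cup N[i_K]$, where $i$ is far from the other $i_l$. Suppose that all elements of $\Rel(I)$ have short derivations. If $u\in(\F^{s'})^{N[i]}$ and $\Lambda(u)\in\sum_{l\geq2}\Lambda[i_l]$, then the components near $i$ of the resulting derivation sum to $u$. Hence $u\in\Rel(N[i])$. Since $D$ is arbitrary, the expected fraction of tuples that violate \eqref{eq:regular} tends to zero. For every fixed $F$, the expected number of vertices that are not $F$-regular is thus $o(N)$.

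\emph{Extension.} Put $\Rel_C=\Rel(\bar C)\cap V_C$. These spaces satisfy (E3) with an arbitrarily small error, by Lemma \ref{lem:sparse}. Given the entire history and the discards, $y|_{V_j}$ is uniform, and $y|_{V_C}$ is uniform subject to its values on $\Rel_C$.

It remains to make the spaces local. Take $\eta$ and $\ell$ from Lemma \ref{lem:extend} with error $\eps/2$, and choose $D$ large. Apply the induction hypothesis with radius $D'+\ell+4$ and a very small error, and let $\mathcal E$ be its exceptional set. Define $\tilde V_j$ and $\widetilde{\Rel}_C$ in the same way as $V_j$ and $\Rel_C$, with three changes. Use only the retained equations within distance $D'$ of $j$ or of $\bar C$, ignore regularity, and set $\tilde V_j=0$ for $j$ within distance $\ell$ of $\mathcal E$.

The new spaces satisfy (E1). The values of $y$ on $\widetilde{\Rel}_C$ are read off from nearby right-hand sides, so they are $\BB_C$-measurable. By \eqref{eq:short}, the new spaces agree with the old ones except at an arbitrarily small expected fraction of the vertices and cells. Each disagreement contributes $O(1)$ to the errors in (E2) and (E3). By Markov's inequality, these two conditions hold with probability at least $1-\eps/2$ over $G$.

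Apply Lemma \ref{lem:extend}. For $j$ at distance more than $\ell$ from $\mathcal E$, the new top $\sigma$-field determines $y_j$ on $\tilde V_j$, and $\BB_j$ already determines it on a complement. So $y_j$ is measurable, which completes the induction.
\end{proof}

\end{document}
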